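\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}

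\begin{document}

\title[Transversality for differentiable modules]{Transversality and comparison for differentiable modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a transversality theorem for $C^*$-algebras that carry a derivation satisfying a Nash inequality. This class contains the algebra of every spectral triple that satisfies Connes' order one and finiteness conditions. It follows that the dimension in the Nash inequality bounds the stable rank, and that Hilbert modules are compared by their ranks up to a factor depending only on this dimension. Neither nuclearity nor any form of freeness is assumed.

A simple infinite dimensional algebra in this class has strict comparison and stable rank one. If it comes from a regular finitely summable spectral triple and has finitely many extremal traces, then it absorbs the Jiang--Su algebra. In the case of a simple algebra with a unique trace, we deduce that the leading eigenvalue asymptotics of Kaad's unbounded Kasparov product determine a finitely generated, non-projective differentiable module up to isomorphism.
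\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The unbounded picture of $KK$-theory, introduced by Baaj and Julg \cite{BJ}, records something that a $KK$-class forgets, namely the growth of eigenvalues. Connes showed how to multiply a spectral triple by a finitely generated projective module \cite{Co96}, and Mesland extended this operation to a large class of unbounded Kasparov modules \cite{Mes}. Kaad \cite{Kaa} then constructed it for \emph{differentiable} Hilbert $C^*$-modules, which need not be projective. He names the asymptotics of eigenvalues as the reason for wanting such a product, and leaves their study for later work.

We start from the question of how much these asymptotics know about the module. One expects the leading coefficient to be a rank. On a manifold the rank says a great deal: a vector bundle embeds in every bundle of sufficiently larger rank, because a generic bundle map is injective. This argument depends on finite dimensionality, and its conclusions fail for general $C^*$-algebras, even simple and nuclear ones, \cite{Vil,Tom}.

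We are thus led to a more basic problem. \emph{Does finite dimensionality in the spectral sense force a $C^*$-algebra to behave like a finite dimensional space?} The model result for metric spaces is Szpilrajn's inequality between Hausdorff dimension and covering dimension \cite{Szp}. For commutative spectral triples one has Connes' reconstruction theorem \cite{Co13}. To our knowledge, neither a bound on the stable rank nor a comparison theorem has been derived from Connes' axioms in the noncommutative case.

We work with a hypothesis that is much weaker than these axioms. A \emph{differentiable structure of dimension at most $N$} on a separable unital $C^*$-algebra $A$ is a derivation into a tracial $L^q$-space which satisfies the $N$-dimensional Nash inequality, see Definition \ref{d:dim}. We write $\precsim$ for Cuntz subequivalence and $d_\si$ for the rank function of a tracial state $\si$. Our first main result is the following:

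\begin{thm}\label{t:A}
For every $N\geq 1$ there is an integer $m=m(N)$ with the following property. If $A$ has a differentiable structure of dimension at most $N$, then
\begin{enumerate}
\item the stable rank of $A$ is at most $m$;
\item if $a,b\in (A\otimes\sK)_+$, the element $b$ is full and $m\, d_\si(a)<d_\si(b)$ for all tracial states $\si$, then $a\precsim b$.
\end{enumerate}
\end{thm}

Commutative examples show that $m$ must grow with $N$. The value produced by our proof is very large and we do not try to optimize it. For simple algebras the dependence on $N$ disappears:

\begin{thm}\label{t:B}
Suppose that $A$ is simple and infinite dimensional and has a differentiable structure of finite dimension. Then $A$ has strict comparison by traces, is pure, and has stable rank one.
\end{thm}

The link with noncommutative geometry is provided by the next result. The conditions on the spectral triple are those of \cite{Co96} and are recalled in Assumption \ref{a:triple} and Section \ref{s:nuc}.

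\begin{thm}\label{t:C}
Suppose that the spectral triple $(\sA,H,D)$ satisfies the order one and finiteness conditions. Then the $C^*$-closure $A$ of $\sA$ has a differentiable structure of finite dimension. Suppose in addition that the triple is regular and finitely summable, and that $A$ is simple and infinite dimensional. Then $A$ is nuclear, and it absorbs the Jiang--Su algebra $\mathcal Z$ provided that it has finitely many extremal tracial states.
\end{thm}

In particular, the simple algebras of Villadsen and Toms with higher stable rank or without strict comparison carry no spectral triple satisfying the order one and finiteness conditions. We make no claim about $\mathcal Z$-stability for larger trace simplices.

We can now answer the question that we started from. In Section \ref{s:prod} we attach to each finitely generated differentiable module $X$ a number $\Vol(X)$, the leading coefficient in the eigenvalue asymptotics of the unbounded Kasparov product of $X$ with $D$.

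\begin{thm}\label{t:D}
Suppose that $(\sA,H,D)$ satisfies the order one and finiteness conditions and is $(p,\infty)$-summable with non-zero Dixmier volume. Suppose that $A$ is simple and infinite dimensional with a unique tracial state. Let $X$ and $Y$ be finitely generated differentiable modules.
\begin{enumerate}
\item If $\Vol(X)<\Vol(Y)$, then $X$ is isomorphic to a closed submodule of $Y$.
\item If neither module is projective, then $X\cong Y$ if and only if $\Vol(X)=\Vol(Y)$.
\end{enumerate}
\end{thm}

Earlier comparison theorems draw on other kinds of structure. Rieffel's results on noncommutative tori use explicit modules \cite{Rie88}. Robert and Winter assume finite nuclear dimension \cite{Rob11,Win}, and Naryshkin treats actions of groups of polynomial growth \cite{Nar}. For reduced group $C^*$-algebras, stable rank one and strict comparison have been obtained from freeness or from boundary dynamics, \cite{DHR,AGKP,Oza}. The papers \cite{DHR,AGKP} use rapid decay to pass from the trace norm to the operator norm, and the Nash inequality has a similar role here.

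Let us describe the proof of Theorem \ref{t:A}. Following Cuntz and Pedersen \cite{CP}, an inequality between ranks yields elements $y_j$ with $\sum y_j^*y_j\approx 1$ on the source and $\sum y_jy_j^*$ small. Haagerup and Thorbj{\o}rnsen \cite{HT} showed that, in an exact algebra, a combination of such elements with large random \emph{matrix} coefficients is bounded below. This compares multiples of the two modules. We have to use \emph{scalar} coefficients, and the combination is then bounded below only outside a defect of small trace. We remove the defect by an iteration. The difficulty is that the part of the target within reach of the defect may already be occupied. We therefore send the defect back and forth until it finds free room. This is an operator version of the alternating paths used by Lyons and Nazarov \cite{LN}. The main new estimate is Lemma \ref{l:route}: the derivative of the resulting family is bounded in $L^q$, independently of the length of the paths. Each step therefore multiplies the derivative by a fixed constant and the trace of the defect by a very small one. The Nash inequality then forces the process to stop.

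The passage to Theorem \ref{t:B} is an instance of the dimension reduction found by Winter \cite{Win} and by Antoine, Perera, Thiel and Vilalta \cite{APTV}. We give a direct proof, and quote Lin's theorem \cite{Lin} for stable rank one. The proof of nuclearity is a F{\o}lner argument in the spirit of Connes \cite{Co89} and of Kirchberg and Vaillant \cite{KV}.

We close with a concrete consequence outside the nuclear setting.

\begin{cor}\label{c:cross}
Let $\Gamma$ be a group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and let $\Gamma$ act isometrically on a closed Riemannian manifold $V$. Then $C(V)\rtimes_r\Gamma$ has finite stable rank. If it is simple and infinite dimensional, then it has strict comparison and stable rank one.
\end{cor}

This applies to the action on $S^2$ of a finitely generated dense free subgroup of $SO(3)$. When $V$ is a point and $\Gamma$ is free, it gives a new proof of the theorem of \cite{AGKP} on strict comparison for free groups.

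\section{Preliminaries on comparison}
Throughout the paper $A$ is a separable unital $C^*$-algebra and $T(A)$ is its set of tracial states. These are extended to $(A\otimes\sK)_+$ by means of the unnormalized trace on $\sK$. The \emph{stable rank} of $A$ is the least $m$ such that the columns $x\in A^m$ with $x^*x$ invertible are dense, \cite{Rie83}.

For $a,b\in(A\otimes\sK)_+$ we write $a\precsim b$ when $z_nbz_n^*\to a$ for some sequence $\{z_n\}$. The equivalence classes $[a]$ form the ordered semigroup $\Cu(A)$. The \emph{rank} of $x=[a]$ is the lower semicontinuous function
\[
\wh x(\si):=d_\si(a):=\lim_{n\to\infty}\si(a^{1/n}),\qquad \si\in T(A).
\]
We write $x'\ll x$ when $x'\leq[(a-\ep)_+]$ for some $\ep>0$. The algebra $A$ has \emph{strict comparison by traces} when the pointwise inequality $\wh x<\wh y$ implies that $x\leq y$.

We use the following standard facts. For the first three see \cite[Section 2]{Ror}, for the fourth \cite[Section 7]{RW}, and for the fifth \cite{Rob13}.
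\begin{enumerate}
\item[(C1)] We have $a\precsim b$ if and only if $(a-\ep)_+\precsim b$ for all $\ep>0$. In that case, for every $\ep>0$ there are $\delta>0$ and $z$ such that $z^*z=(a-\ep)_+$ and $zz^*$ lies in the hereditary subalgebra generated by $(b-\delta)_+$.
\item[(C2)] If $u\leq w$ are selfadjoint, then $u_+\precsim w_+$.
\item[(C3)] We may write $(a-\ep)_+=z^*z$ with $zz^*$ a finite matrix over $A$. Hence, if $x'\ll x$, there is a positive matrix $g$ with $\wh{x'}(\si)\leq\si(g)\leq\wh x(\si)$ for all $\si$.
\item[(C4)] If $x'\ll x\leq y$, then $x'+z\leq y\leq x+z$ for some $z$.
\item[(C5)] If $x'\ll x\leq y+z$, then $x'\leq y+s$ for some $s$ with $s\leq x$ and $s\leq z$.
\end{enumerate}

\begin{lemma}\label{l:dini}
Suppose that $k\wh x<\wh y$ for some $k\in\mathbb N$, and let $x'\ll x$. Then there is a $y'\ll y$, represented by a finite matrix, with $\inf(\wh{y'}-k\wh{x'})>0$. If $y$ is full, then $y'$ may be chosen full.
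\end{lemma}
\begin{proof}
Write $y=[b]$ and choose $g$ as in (C3). As $\delta\searrow0$, the lower semicontinuous functions $\si\mapsto d_\si((b-\delta)_+)-k\si(g)$ increase to a strictly positive function. Since $T(A)$ is compact, one of them has a strictly positive infimum. If $b$ is full, then so is $(b-\delta)_+$ for small $\delta$, because $A$ is unital.
\end{proof}

The next lemma is a version of results in \cite{CP}.

\begin{lemma}\label{l:cp}
Let $g,\beta\in A_+$ with $\beta$ full, and suppose that $\si(g)<\si(\beta)$ for all $\si\in T(A)$. Then there are finitely many $y_j\in A$ with $g\leq\sum y_j^*y_j$ and $\sum y_jy_j^*\leq2\beta$.
\end{lemma}
\begin{proof}
For $s,t\in A_+$ write $s\to t$ when $s\leq\sum y_j^*y_j$ and $\sum y_jy_j^*\leq t$ for some finite family $(y_j)$. This relation respects sums and positive multiples. Suppose that $s\to t\to u$, by means of $(y_j)$ and $(z_i)$, and that $t$ is invertible. Then the elements $z_i(\sum_k z_k^*z_k)^{-1/2}y_j$ show that $s\to u$.

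The selfadjoint elements that dominate a finite sum $\sum(z_i^*z_i-z_iz_i^*)$ form a convex cone with non-empty interior. A non-zero functional that is positive on this cone is a positive multiple of a tracial state. By the Hahn--Banach theorem the cone contains $\beta-g$. Putting $c:=1+\sum z_i^*z_i$ we get $g+c\to\beta+c$, and by induction $kg+c\to k\beta+c$ for all $k$.

Since $\beta$ is full we may write $1=\sum w_i^*\beta w_i$. The elements $\beta^{1/2}w_ic^{1/2}$ show that $c\to k\beta$ for large $k$. Hence $kg+c\to k\beta+c\to 2k\beta$, and the lemma follows.
\end{proof}

\section{Differentiable structures of finite dimension}
Throughout this section we fix a real number $N\geq1$ and put
\[
q:=2N .
\]
For a von Neumann algebra $M$ with a faithful normal finite trace $\tau$ we write $\|u\|_r=\tau(|u|^r)^{1/r}$ for the norm on $L^r(M)$.

\begin{dfn}\label{d:dim}
A \emph{differentiable structure of dimension at most $N$} on $A$ consists of a unital inclusion of $A$ in such a von Neumann algebra $M$, a dense unital $*$-subalgebra $\sA\subseteq A$ and a derivation $\pa:\sA\to L^q(M)$, such that
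\begin{enumerate}
\item $\pa(a^*)=\pa(a)^*$, and $\pa$ is closable as an operator from $A$ to $L^2(M)$;
\item there is a constant $C>0$ for which the Nash inequality
\begin{equation}\label{eq:nash}
\|a\|_2\leq C\big(\la^{N/2}\|a\|_1+\la^{-1}\|\pa a\|_2\big)
\end{equation}
holds for all $a\in\sA$ and $\la\geq1$.
\end{enumerate}
\end{dfn}

Whenever we use such a structure, we replace $\sA$ by its completion in the norm $\|a\|+\|\pa a\|_q$. This is a Banach $*$-subalgebra of $A$ on which \eqref{eq:nash} still holds.

\subsection{Stabilization and functional calculus}\label{ss:calc}
Equip $M_n(M)$ with the trace $\Tr\otimes\tau$ and apply $\pa$ entrywise. This gives a differentiable structure on $M_n(A)$ \emph{with the same $N$}. Indeed, each norm in \eqref{eq:nash} is equivalent to the sum of the corresponding norms of the entries, so only the constant $C$ changes.

Let $F:\mathbb R\to\mathbb R$ be smooth with compactly supported derivative. Write $F'(t)=\int\phi(s)e^{ist}\,ds$ and $[F]:=\int|\phi(s)|\,ds$. When $F$ is odd and $x=u|x|$ is the polar decomposition of a rectangular matrix over $A$, we put $F\langle x\rangle:=uF(|x|)$. This element is both a left and a right multiple of $x$ by matrices over $A$.

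\begin{lemma}\label{l:calc}
If $b\in\sA$ is selfadjoint, then $F(b)\in\sA$ and $\|\pa F(b)\|_q\leq[F]\,\|\pa b\|_q$.

Let $x$ be a rectangular matrix over $\sA$. Then $F(|x|)$ and $F(|x^*|)$ for even $F$, and $F\langle x\rangle$ for odd $F$, are matrices over $\sA$ whose derivatives have $L^q$-norm at most $2[F]\,\|\pa x\|_q$.
\end{lemma}
\begin{proof}
Duhamel's formula gives $\|\pa e^{isb}\|_q\leq|s|\,\|\pa b\|_q$. The first claim thus follows from
\[
F(b)=F(0)+\int\phi(s)\,\frac{e^{isb}-1}{is}\,ds .
\]
The elements in the second claim are corners of $F(b)$ for $b=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$.
\end{proof}

The Nash inequality enters our argument only through the following estimate, which is proved in the appendix.

\begin{prop}\label{p:vol}
There is a constant $c>0$ such that every positive $h\in\sA$ with $\|h\|=1$ satisfies
\[
\tau(h^2)\geq c\,(1+\|\pa h\|_q)^{-q}.
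\]
\end{prop}

\subsection{Example: Spectral triples}
Let $(\sA,H,D)$ be a unital spectral triple, let $A\subseteq\sL(H)$ be the closure of $\sA$ and put $H_\infty:=\bigcap_k\Dom(D^k)$.

\begin{assum}\label{a:triple}
We consider the following two conditions:
\begin{enumerate}
\item \emph{Finiteness.} There are a faithful tracial state $\tau$ on $A$ and a projection $e\in M_n(\sA)$ such that $H=eL^2(A,\tau)^n$ and $H_\infty=e\sA^n$. We denote the resulting right action of $A$ on $H$ by $\rho$.
\item \emph{Order one.} The operators $a$ and $[D,a]$ commute with $\rho(A)$ for all $a\in\sA$.
\end{enumerate}
\end{assum}

In \cite{Co96} the right action is $\rho(b)=Jb^*J^{-1}$ for a real structure $J$, and $\tau$ comes from a Dixmier trace. We need neither of these facts.

\begin{prop}\label{p:triple}
Under Assumption \ref{a:triple}, the derivation $\pa=i[D,\cdot\,]$ is a differentiable structure of finite dimension on $A$.
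\end{prop}
\begin{proof}
The commutant of $\rho(A)$ is $M:=eM_n(A'')e$, where $A''$ is formed in $L^2(A,\tau)$. We give it the trace $\Tr\otimes\tau$. By the order one condition it contains $A$ and $\pa(\sA)$.

Let $E:=eA^n$ with its Hilbert module norm, and let $\xi_1,\dots,\xi_n\in H_\infty$ be the columns of $e$. For $T\in M$ and $\xi,\eta\in E$ we have
\[
\|T\|_2^2=\sum_j\|T\xi_j\|^2,\qquad \|T\xi\|\leq\|T\|_2\|\xi\|_E,\qquad|\langle\eta,T\xi\rangle|\leq\|T\|_1\|\xi\|_E\|\eta\|_E .
\]
If $a_k\to0$ in $A$, then $\langle\eta,\pa(a_k)\xi_j\rangle\to0$ for all $\eta\in H_\infty$. Hence $\pa$ is closable.

The closed graph theorem, applied to the inclusion of the Fr\'echet space $H_\infty$ in $E$, gives $s\geq1$ and $C_0>0$ with
\begin{equation}\label{eq:sob}
\|\xi\|_E\leq C_0\|(1+|D|)^s\xi\|\qquad\text{for all }\xi\in H_\infty .
\end{equation}
Let $P_\la$ be the spectral projection of $|D|$ for $[0,\la]$, where $\la\geq1$. Pairing with unit vectors in $P_\la H$ and using \eqref{eq:sob}, we find that $\|P_\la a\xi_j\|\leq C_1\la^s\|a\|_1$. Since $D\xi_j\in E$ we also have
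\[
\|(1-P_\la)a\xi_j\|\leq\la^{-1}\|Da\xi_j\|\leq C_2\la^{-1}\big(\|\pa a\|_2+\|a\|_2\big).
\]
Sum over $j$, and replace $\la$ by a large fixed multiple of $\la$ in order to absorb the last term. This yields \eqref{eq:nash} with $N=2s$.
\end{proof}

\subsection{Example: Crossed products}\label{ss:cross}
Let $\Gamma$ be a countable group and let $\beta$ be a $1$-cocycle for an orthogonal representation of $\Gamma$. Suppose that $\Gamma$ has rapid decay with respect to the length function $\|\beta(\cdot)\|$. Groups that act properly and cocompactly on $\mathrm{CAT}(0)$ cube complexes admit such a cocycle: they have rapid decay \cite{CR}, and a cocycle for which $\|\beta(\cdot)\|^2$ is comparable to the word length \cite{NR}.

Let $\Gamma$ act isometrically on a closed Riemannian manifold $V$. Give $TV$ the product of the volume measure and the Gaussian measure on the fibres. Let $\Omega$ be the Gaussian probability space of the representation, and write $\omega_t$ for the Gaussian variable associated with $\beta(t)$. We put $M:=L^\infty(TV\times\Omega)\rtimes\Gamma$ and define a $*$-derivation on the algebraic crossed product $C^\infty(V)\rtimes\Gamma$ by
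\[
\pa(fu_t):=(df+i\omega_tf)u_t .
\]
For $a=\sum f_tu_t$ we have $\|\pa a\|_2^2=\sum_t\big(\|df_t\|_2^2+\|\beta(t)\|^2\|f_t\|_2^2\big)$. In particular $\pa$ is closable.

Let $P_\la$ be the $L^2$-projection onto the span of the elements $fu_t$, where $\|\beta(t)\|\leq\la$ and $f$ is a Laplace eigenfunction with eigenvalue at most $\la^2$. Then $\|a-P_\la a\|_2\leq\la^{-1}\|\pa a\|_2$. For $a$ in this span, rapid decay and the Sobolev embedding on $V$ give
\[
\|a\|\leq\Big\|\sum_t\|f_t\|_\infty u_t\Big\|\leq C\la^s\|a\|_2
\]
for some $C$ and $s$. By duality, $\|P_\la a\|_2\leq C\la^s\|a\|_1$ for all $a$. Thus $C(V)\rtimes_r\Gamma$ has a differentiable structure of finite dimension, and Corollary \ref{c:cross} follows from Theorems \ref{t:A} and \ref{t:B}.

\section{The transversality theorem}\label{s:trans}
In this section $A$ has a differentiable structure of dimension at most $N$, and $q=2N$. We fix a constant $0<\ga\leq2^{-q}$, a finite family $y=(y_j)$ in $\sA$ and a positive contraction $g\in\sA$, subject to the following:

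\begin{assum}\label{a:family}
We have
\[
\sum y_j^*y_j\leq1,\qquad\Big(\sum y_j^*y_j\Big)g=g\qquad\text{and}\qquad\sum y_jy_j^*\leq\ga .
\]
\end{assum}

We put $Z:=\ov{\sum y_jA}\cap\ov{Ag}$. Its elements act as module maps from $\ov{gA}$ to $\ov{\sum y_jA}$.
\medskip

\emph{Our goal is to show that, if $\ga$ is small in terms of $N$ alone, then a generic $x\in Z$ is injective where $g=1$, in the sense that $x^*x+(1-g)^2$ is invertible.}

\subsection{Square functions}
For a finite family $u=(u_\alpha)$ in $L^q(M)$ we put
\[
\|u\|_{(q)}:=\max\Big\{\big\|\big(\textstyle\sum u_\alpha^*u_\alpha\big)^{1/2}\big\|_q\,,\ \big\|\big(\textstyle\sum u_\alpha u_\alpha^*\big)^{1/2}\big\|_q\Big\}.
\]
This is the larger of the $L^q$-norms of a column and of a row, so it is a norm. The product $uz$ of two families is the family of all products $u_\alpha z_\beta$, and $u\sqcup z$ is their disjoint union. We call a family $z$ in $M$ \emph{$\varrho$-contractive}, for $\varrho\leq1$, when $\sum z_\beta^*z_\beta\leq1$ and $\sum z_\beta z_\beta^*\leq\varrho$.

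\begin{lemma}\label{l:square}
If $z$ is $\varrho$-contractive, then
\[
\|zu\|_{(q)}\leq\|u\|_{(q)}\qquad\text{and}\qquad\|uz\|_{(q)}\leq\varrho^{1/q}\|u\|_{(q)} .
\]
\end{lemma}
\begin{proof}
The map $\Theta(T):=\sum z_\beta^*Tz_\beta$ has norm at most $1$ on $M$ and at most $\varrho$ on $L^1(M)$. By interpolation it has norm at most $\varrho^{2/q}$ on $L^{q/2}(M)$. Likewise, $\Theta'(T):=\sum z_\beta Tz_\beta^*$ is a contraction on $L^{q/2}(M)$. It remains to observe that
\begin{align*}
\textstyle\sum|z_\beta u_\alpha|^2&\leq\textstyle\sum|u_\alpha|^2, & \textstyle\sum|(z_\beta u_\alpha)^*|^2&=\Theta'\big(\textstyle\sum|u_\alpha^*|^2\big),\\
\textstyle\sum|u_\alpha z_\beta|^2&=\Theta\big(\textstyle\sum|u_\alpha|^2\big), & \textstyle\sum|(u_\alpha z_\beta)^*|^2&\leq\varrho\textstyle\sum|u_\alpha^*|^2,
\end{align*}
and that $\varrho^{1/2}\leq\varrho^{1/q}$.
\end{proof}

Let $\zeta_\alpha$ be independent and uniformly distributed on the unit circle. The noncommutative Khintchine inequality \cite{LP} provides a constant $C_q$, depending only on $q$, such that
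\begin{equation}\label{eq:khin}
\mathbb E\,\Big\|\sum\zeta_\alpha u_\alpha\Big\|_q\leq C_q\|u\|_{(q)} .
\end{equation}
It is usually stated for random signs. The present version follows, since multiplying the $\zeta_\alpha$ by independent signs does not change their distribution.

\subsection{The defect}
We fix three smooth functions with compactly supported derivatives:
\begin{enumerate}
\item an even function $\psi:\mathbb R\to[0,1]$ with $\psi(t)=1$ for $t^2\leq1/8$ and $\psi(t)=0$ for $t^2\geq1/4$;
\item an odd function $\vartheta$ with $\vartheta(t)=\pi/2$ for $t\geq1/8$;
\item an odd function $\chi$ with $\chi(t)=t$ for $|t|\leq1$, $0\leq\chi'\leq1$ and $|\chi|\leq2$.
\end{enumerate}
\emph{In the rest of this section the constants $\Lambda_1,\Lambda_2,\dots$ depend only on $q$ and on these functions.}

A \emph{stage} is a pair $(x,r)$ with $x\in Z\cap\sA$ and $r\geq1$. We associate with it the elements
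\[
T:=x^*x+r^2(1-g)^2,\quad h:=\psi(T^{1/2}),\quad v:=(\sin\vartheta)\langle x\rangle,\quad f:=(\cos\vartheta)(|x^*|)
\]
and the number
\[
L:=1+\|\pa x\|_q+r\|\pa g\|_q+\|\pa y\|_{(q)} .
\]
We call $h$ the \emph{defect}. The element $f$ marks the part of the target that $x$ leaves free. Observe that $\|h\|=1$ unless $T$ is invertible.

\begin{lemma}\label{l:stage}
The elements $h$, $v$ and $f$ belong to $\sA$, and
\[
\|\pa h\|_q+\|\pa v\|_q+\|\pa f\|_q\leq\Lambda_1L .
\]
Moreover $vv^*+f^2=1$, $h\in\ov{gAg}$, $v^*\in\ov{gA}$ and $f-1\in\ov{xA}$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{l:calc}, since $T^{1/2}$ is the modulus of the column with entries $x$ and $r(1-g)$. We have $vv^*=(\sin^2\vartheta)(|x^*|)$. Since $T-r^2\in\ov{gAg}$ and $\psi(r)=0$, we get $h\in\ov{gAg}$. Finally $v\in Ax\subseteq\ov{Ag}$ and $\cos\vartheta(0)=1$.
\end{proof}

\subsection{Rerouting}
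We want to map the defect into the free part of the target. The family $fyh$ may be much too small for this purpose, because $yh$ may lie in the range of $v$. We therefore pull the occupied part back by $v^*$ and apply $y$ again, as often as necessary.

\begin{lemma}\label{l:route}
Let $(x,r)$ be a stage and let $\ep>0$. There is a finite family $K=(K_\alpha)$ in $Z\cap f\sA$ such that
\begin{enumerate}
\item $\sum K_\alpha^*K_\alpha\leq h^2$ and $\big\|h^2-\sum K_\alpha^*K_\alpha\big\|_2\leq\ep$;
\item $\sum K_\alpha K_\alpha^*\leq2\ga$;
\item $\|\pa K\|_{(q)}\leq\Lambda_2L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The family $S:=v^*y$ is $\ga$-contractive. Define families $Q_\ell$ by
\[
Q_0:=\emptyset,\qquad Q_{\ell+1}:=fy\,\sqcup\,Q_\ell S .
\]
For a family $u$ we abbreviate $\sum u_\alpha^*u_\alpha$ by $\Sigma(u)$. If $Q_\ell$ is $2\ga$-contractive, then
\[
\Sigma(Q_{\ell+1})=\sum_jy_j^*\big(f^2+v\Sigma(Q_\ell)v^*\big)y_j\leq\sum_jy_j^*y_j\leq1,
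\]
and the opposite sum for $Q_{\ell+1}$ is at most $\ga+2\ga^2\leq2\ga$. Hence every $Q_\ell$ is $2\ga$-contractive. We take $K:=Q_\ell h$ for a large $\ell$. This gives (2), and Lemma \ref{l:stage} shows that $K$ lies in $Z\cap f\sA$.

For $z\in\ov{gA}$ we have $\Sigma(fyz)+\Sigma(Sz)=z^*\Sigma(y)z=z^*z$, and the members of $Sz$ lie in $\ov{gA}$ again. By induction on $\ell$,
\[
\Sigma(Q_\ell z)+\Sigma(S^\ell z)=z^*z\qquad\text{for all }z\in\ov{gA}.
\]
For $z=h$ the remainder $\Sigma(S^\ell h)$ is a positive contraction. Since $S^\ell h$ is $\ga^\ell$-contractive and $\tau$ is a trace, the remainder has trace at most $\ga^\ell\tau(1)$. This proves (1) for large $\ell$.

By the Leibniz rule, $\pa Q_{\ell+1}=\pa(fy)\sqcup\big(\pa(Q_\ell)S+Q_\ell\,\pa S\big)$. Lemma \ref{l:square} therefore gives
\[
\|\pa Q_{\ell+1}\|_{(q)}\leq\|\pa(fy)\|_{(q)}+\|\pa S\|_{(q)}+\ga^{1/q}\|\pa Q_\ell\|_{(q)} .
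\]
Since $\ga^{1/q}\leq1/2$, we obtain for every $\ell$ that
\[
\|\pa Q_\ell\|_{(q)}\leq2\big(\|\pa(fy)\|_{(q)}+\|\pa S\|_{(q)}\big)\leq2\big(\|\pa f\|_q+\|\pa v\|_q+2\|\pa y\|_{(q)}\big).
\]
Finally $\|\pa K\|_{(q)}\leq\|\pa Q_\ell\|_{(q)}+\|\pa h\|_q$, and (3) follows from Lemma \ref{l:stage}.
\end{proof}

\subsection{Rounding}
We now replace the family $K$ by a single element.

\begin{lemma}\label{l:round}
Let $(x,r)$ be a stage with $h\neq0$. There is a $w\in Z\cap\sA\cap fA$ such that
\[
\|w\|\leq2,\qquad\|w^*w-h^2\|_2^2\leq12\,\ga\,\tau(h^2),\qquad\|\pa w\|_q\leq\Lambda_3L .
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:route} with $\ep^2=\ga\,\tau(h^2)$, and put $W:=\sum\zeta_\alpha K_\alpha$. The random variables $\bar\zeta_\alpha\zeta_\beta$, $\alpha\neq\beta$, are orthonormal. Hence
\[
\mathbb E\,\Big\|W^*W-\sum K_\alpha^*K_\alpha\Big\|_2^2=\sum_{\alpha\neq\beta}\tau(K_\beta^*K_\alpha K_\alpha^*K_\beta)\leq2\ga\,\tau(h^2).
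\]
By \eqref{eq:khin} we also have $\mathbb E\|\pa W\|_q\leq C_q\Lambda_2L$. By Markov's inequality we can choose the $\zeta_\alpha$ so that both quantities are at most three times these bounds. Then
\[
\|W^*W-h^2\|_2^2\leq(\sqrt6+1)^2\ga\,\tau(h^2)\leq12\,\ga\,\tau(h^2).
\]

Put $w:=\chi\langle W\rangle$. It is both a left and a right multiple of $W$, so it lies in $Z\cap fA$. The bound on $\pa w$ follows from Lemma \ref{l:calc}. We have $w^*w=\theta(W^*W)$, where $\theta(t):=\chi(\sqrt t)^2$ has Lipschitz constant one and $\theta(h^2)=h^2$. Such a function does not increase $L^2$-distances between positive elements, so $\|w^*w-h^2\|_2\leq\|W^*W-h^2\|_2$.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{p:step}
Let $(x,r)$ and $w$ be as in Lemma \ref{l:round}. Then $(x',r'):=(2x+w,2r)$ is a stage, and its data $h'$ and $L'$ satisfy
\[
\tau(h'^2)\leq200\,\ga\,\tau(h^2)\qquad\text{and}\qquad L'\leq\Lambda_4L .
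\]
\end{prop}
\begin{proof}
The second estimate holds with $\Lambda_4=2+\Lambda_3$. For the first, let $\Pi\in M$ be the spectral projection of $|x^*|$ for $[0,1/8]$. Since $w\in fA$ we have $\Pi w=w$. The element $u:=\Pi x$ has norm at most $1/8$, and hence
\[
2(x^*w+w^*x)=2(u^*w+w^*u)\geq-\tfrac12w^*w-8u^*u\geq-\tfrac12w^*w-\tfrac18 .
\]
By the choice of $\psi$ we have $4T+\frac12h^2\geq\frac12$. With $R:=w^*w-h^2$ we conclude that
\[
T'=4T+2(x^*w+w^*x)+w^*w\geq4T+\tfrac12w^*w-\tfrac18\geq\tfrac38+\tfrac12R .
\]
Let $P\in M$ be the spectral projection of $T'$ for $[0,1/4]$. Compressing the last inequality by $P$ gives $PRP\leq-\frac14P$. Therefore
\[
\tau(h'^2)\leq\tau(P)\leq16\|PRP\|_2^2\leq16\|R\|_2^2\leq200\,\ga\,\tau(h^2).\qedhere
\]
\end{proof}

We stress that $\Lambda_4$ does not depend on $\ga$. We may thus define
\[
\ga_N:=\min\big\{2^{-q},\,(400\,\Lambda_4^q)^{-1}\big\},
\]
and this number depends only on $N$.

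\begin{thm}\label{t:trans}
Suppose that Assumption \ref{a:family} holds with $\ga=\ga_N$. For every $x_0\in Z\cap\sA$ and $\ep>0$ there is an $x\in Z\cap\sA$ such that $\|x-x_0\|\leq\ep$ and $x^*x+(1-g)^2$ is invertible.
\end{thm}
\begin{proof}
Choose $r_1\geq\max\{1,2/\ep\}$ and put $x_1:=r_1x_0$. As long as $T_k$ is not invertible, Proposition \ref{p:step} leads from the stage $(x_k,r_k)$ to a stage $(x_{k+1},r_{k+1})$.

Suppose that this goes on forever. Then $\|h_k\|=1$ for all $k$. By Proposition \ref{p:vol} and Lemma \ref{l:stage}, the numbers $\tau(h_k^2)L_k^q$ are bounded below by $c(1+\Lambda_1)^{-q}>0$. But each step multiplies this number by at most $200\,\ga_N\Lambda_4^q\leq1/2$, which is a contradiction.

Hence some $T_k$ is invertible. For $x:=x_k/r_k$ we have $x^*x+(1-g)^2=r_k^{-2}T_k$. Since $\|x_{j+1}/r_{j+1}-x_j/r_j\|\leq1/r_j$ and $r_{j+1}=2r_j$, we also have $\|x-x_0\|\leq2/r_1\leq\ep$.
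\end{proof}

\section{Stable rank and comparison}
We fix an integer $m\geq24/\ga_N$. By Subsection \ref{ss:calc}, Theorem \ref{t:trans} applies with the same constant $\ga_N$ to every matrix algebra over $A$.

\begin{proof}[Proof of Theorem \ref{t:A}]
(1): Work in $M_m(A)$ with $y_j:=m^{-1/2}e_{j1}$ and $g:=e_{11}$. Then $\sum y_j^*y_j=g$ and $\sum y_jy_j^*=1/m$, and $Z$ is the first column $A^m$. Theorem \ref{t:trans} approximates every element of $\sA^m$ by columns $x$ with $x^*x$ invertible.

(2): By (C1), (C3) and Lemma \ref{l:dini} we may suppose that $a$ and $b$ are contractions in some $M_n(A)$. Replacing $A$ by $M_n(A)$, we take $n=1$. Let $\ep>0$ and put $g_0:=\min\{1,a/\ep\}$. Then $\si(g_0)<d_\si(b)/m$ for all $\si\in T(A)$. By compactness there is a $k$ such that $\si(g_0)<\si(b^{1/k})/m$ for all $\si$. Lemma \ref{l:cp} yields elements $z_j\in\ov{bA}$ with
\[
g_0\leq\sum z_j^*z_j\qquad\text{and}\qquad\sum z_jz_j^*\leq2/m .
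\]

There are positive elements $b_1\in\sA$ arbitrarily close to $b$ with $b_1\precsim b$. Indeed, take a selfadjoint $b'\in\sA$ with $\|b-b'\|\leq\eta$, and apply to it a smooth non-negative approximation of $t\mapsto t_+$ that vanishes for $t\leq\eta$. The result is subequivalent to $(b'-\eta)_+$, and hence to $b$ by (C2). We may therefore approximate the $z_j$ by elements $z_j'\in b_1\sA$ such that
\[
s:=\sum z_j'^*z_j'\geq g_0-\tfrac14\qquad\text{and}\qquad\sum z_j'z_j'^*\leq3/m .
\]

Choose a smooth function $\theta:\mathbb R\to[0,1]$ with $\theta(t)=0$ for $t\leq1/4$ and $\theta(t)=1$ for $t\geq1/2$. Put
\[
\kappa(t):=t^{-1/2}\theta(2t),\qquad y_j:=z_j'\kappa(s),\qquad g:=\theta(s).
\]
Then $\sum y_j^*y_j=\theta(2s)^2$ acts as a unit on $g$. Since $\kappa^2\leq8$ we have $\sum y_jy_j^*\leq24/m\leq\ga_N$. Theorem \ref{t:trans} thus gives an $x\in\ov{b_1A}$ and a $\delta>0$ with $x^*x+(1-g)^2\geq\delta$. Multiplying on both sides by $(s-\frac12)_+$, which annihilates $1-g$, we find that $(s-\frac12)_+\precsim x^*x$. Using (C2) we conclude that
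\[
(a-\ep)_+\precsim(g_0-\tfrac34)_+\precsim(s-\tfrac12)_+\precsim x^*x\sim xx^*\precsim b_1\precsim b .
\]
Since $\ep>0$ was arbitrary, $a\precsim b$.
\end{proof}

\section{Strict comparison}
In this section $A$ is simple and infinite dimensional and has a differentiable structure of finite dimension. Every non-zero element is full, so Theorem \ref{t:A} gives an $m\geq2$ such that
\begin{equation}\label{eq:mcomp}
m\wh x<\wh y\ \Longrightarrow\ x\leq y\qquad\text{for all }x,y\in\Cu(A).
\end{equation}

\emph{We remove the factor $m$ by repeatedly splitting off a common piece from $x$ and $y$.} The pieces are supplied by the next lemma.

\begin{lemma}\label{l:rank}
Let $g$ be a positive matrix over $A$ and let $\ep>0$. There are $e''\ll e'\ll e$ in $\Cu(A)$ with
\[
\si(g)-\ep\leq\wh{e''}(\si)\leq\wh e(\si)\leq\si(g)\qquad\text{for all }\si\in T(A).
\]
\end{lemma}
\begin{proof}
By Glimm's lemma, $A$ contains arbitrarily many non-zero positive elements that are pairwise orthogonal and equivalent. Hence there is a non-zero $c\in A_+$ with $d_\si(c)\leq\ep/2$ for all $\si$. Suppose that $g\in M_n(A)$. By simplicity there are finitely many columns $z_i\in A^nc^{1/2}$ with $\sum z_iz_i^*=1_n$. The element $t:=\sum z_i^*gz_i$ lies in $\ov{cAc}$ and satisfies $\si(t)=\si(g)$.

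For $\la\in[0,1]$ consider the finite sum $e_\la:=\sum_{j\geq1}[(t-j-\la)_+]$. For every real $u>0$, the number of integers $j\geq1$ with $u>j+\la$ lies between $u-2$ and $u$. Integrating against the spectral measure of $t$ we get
\[
\si(t)-2d_\si(t)\leq\wh{e_\la}(\si)\leq\si(t).
\]
The classes $e_1\ll e_{1/2}\ll e_0$ therefore have the required properties.
\end{proof}

\begin{prop}\label{p:strict}
The algebra $A$ has strict comparison by traces.
\end{prop}
\begin{proof}
Fix $\eta>0$. By Lemma \ref{l:dini} it suffices to prove the following statement for all $t>0$:
\[
P(t):\qquad\text{if }\ \sup\wh x\leq t\ \text{ and }\ \inf(\wh y-\wh x)>\eta,\ \text{ then }\ x\leq y .
\]
The statement $P(\eta/m)$ follows from \eqref{eq:mcomp}. We show that $P(t)$ implies $P\big((1+\frac1{2m})t\big)$.

Let $x\neq0$ and $y$ satisfy the hypotheses of the latter statement, and let $x''\ll x'\ll x$. It is enough to prove that $x''\leq y$. By (C3) there is a function $F(\si)=\si(g)$ with $\wh{x'}\leq F\leq\wh x$. For a small $\ep>0$, Lemma \ref{l:rank} gives $e''\ll e'\ll e$ with
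\[
\frac F{m+1}-\ep\leq\wh{e''}\leq\wh e\leq\frac F{m+1}.
\]
By \eqref{eq:mcomp} we have $e\leq x$ and $e\leq y$. By (C4) there are $z$ and $c$ with
\[
e''+z\leq x\leq e'+z\qquad\text{and}\qquad e'+c\leq y\leq e+c .
\]
By (C5) there is an $s$ with $s\leq x'$, $s\leq z$ and $x''\leq e'+s$.

We have $\wh s\leq F$ and $\wh s\leq\wh x-F/(m+1)+\ep$, and hence $(1+\frac1{m+1})\wh s\leq\wh x+\ep$. Moreover,
\[
\wh c-\wh s\geq(\wh y-\wh e)-(\wh x-\wh{e''})\geq\wh y-\wh x-\ep .
\]
Since $m+1<2m$, the pair $(s,c)$ satisfies the hypotheses of $P(t)$ when $\ep$ is small. Thus $s\leq c$, and $x''\leq e'+c\leq y$.
\end{proof}

Recall that $A$ is \emph{pure} when $\Cu(A)$ is almost unperforated and almost divisible, \cite{Win}. The first property means that $(k+1)x\leq ky$ implies $x\leq y$. The second means that for all $x'\ll x$ and $k\in\mathbb N$ there is an $e$ with $ke\leq x$ and $x'\leq(k+1)e$. Lin proved that a separable, simple and finite $C^*$-algebra with these two properties has stable rank one, \cite{Lin}.

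\begin{proof}[Proof of Theorem \ref{t:B}]
Suppose that $(k+1)x\leq ky$ with $y\neq0$. Every $x'\ll x$ has finite rank, so $\wh{x'}<\wh y$. By Proposition \ref{p:strict} we get $x'\leq y$, and hence $x\leq y$.

Next let $x'\ll x$ with $x'\neq0$, and choose $g$ as in (C3). The function $F(\si)=\si(g)$ has a strictly positive minimum. Lemma \ref{l:rank}, applied to $g/(k+\frac12)$, gives an $e$ with $F/(k+1)<\wh e<F/k$. Strict comparison yields $ke\leq x$ and $x'\leq(k+1)e$.

Thus $A$ is pure. It is finite because it has a faithful trace, so Lin's theorem applies.
\end{proof}

\section{Nuclearity and \texorpdfstring{$\mathcal Z$}{Z}-stability}\label{s:nuc}
In this section $(\sA,H,D)$ satisfies Assumption \ref{a:triple}. We assume that it is \emph{finitely summable}, meaning that some power of $(1+|D|)^{-1}$ is of trace class. We also assume that it is \emph{regular}. All we use of this condition is that $\rho(\sA)$ lies in the domain of every power of $\delta=[|D|,\cdot\,]$. In the presence of a real structure this follows from the usual regularity of the left action.

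\begin{prop}\label{p:nuc}
If the Hilbert module $E=eA^n$ is full, then $A$ is nuclear.
\end{prop}
\begin{proof}
Let $\{\eta_j\}$ be an orthonormal basis of eigenvectors of $D$, and put $T_\la:=(|D|+\la)^{-k}$ for $\la\geq1$. By \eqref{eq:sob} and finite summability we can fix the integer $k$ so large that $T_\la:H\to E$ is bounded and $\sum_j\|T_\la\eta_j\|_E^2<\infty$. Define
\[
\zeta:=(T_\la\eta_j)_j\in\ell^2\otimes E\qquad\text{and}\qquad K=K_\la:=\langle\zeta,\zeta\rangle\in A .
\]
The $\eta_j$ span a dense subspace of $E$. A state vanishing on $K$ would therefore vanish on $\langle E,E\rangle$, which is impossible. Thus $K$ is invertible. Moreover $\la^{-2k}K_1\leq K_\la\leq K_1$.

Let $b\in\sA$ be selfadjoint. By regularity,
\[
W:=T_\la^{-1}\rho(b)T_\la=\sum_{j=0}^k\binom kj\delta^j(\rho(b))(|D|+\la)^{-j}=\rho(b)+O(\la^{-1}).
\]
The identity $\rho(b)T_\la=T_\la W$ says that $\zeta b=(W^t\otimes1)\zeta$, where the transpose is taken in the basis $\{\eta_j\}$. Since $a\mapsto\rho(a)^t$ is a $*$-homomorphism, the formula
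\[
\Psi_\la(a):=K^{-1/2}\big\langle\zeta,(\rho(a)^t\otimes1)\zeta\big\rangle K^{-1/2}
\]
defines a unital completely positive map on $A$. Truncating $\zeta$ shows that it is a norm limit of completely positive contractions that factor through matrix algebras. We have
\[
\Psi_\la(b)=K^{1/2}bK^{-1/2}+O(\la^{-1}).
\]

Since $\Psi_\la(b)$ is selfadjoint, the element $Y:=K^{1/2}bK^{-1/2}-K^{-1/2}bK^{1/2}$ is $O(\la^{-1})$. The element $c:=K^{1/2}bK^{-1/2}-b$ solves $K^{1/2}c+cK^{1/2}=K^{1/2}Y$, so
\[
c=\int_0^\infty K^{1/2}e^{-tK^{1/2}}\,Y\,e^{-tK^{1/2}}\,dt .
\]
Let $\beta\leq\alpha$ be the extreme points of the spectrum of $K^{1/2}$. Then $\alpha/\beta=O(\la^k)$, and
\[
\|c\|\leq\|Y\|\int_0^\infty\min\{\alpha,1/t\}\,e^{-t\beta}\,dt\leq\|Y\|\big(2+\log(\alpha/\beta)\big)\longrightarrow0 .
\]
Hence $\Psi_\la(b)\to b$ as $\la\to\infty$, and $A$ has the completely positive approximation property.
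\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
The first claim is Proposition \ref{p:triple}. If $A$ is simple, then $E$ is full and $A$ is nuclear by Proposition \ref{p:nuc}. It has strict comparison by Theorem \ref{t:B}. Matui and Sato proved that a unital, separable, simple, infinite dimensional and nuclear $C^*$-algebra with strict comparison and finitely many extremal tracial states absorbs $\mathcal Z$, \cite{MS}.
\end{proof}

\section{Relation to the unbounded Kasparov product}\label{s:prod}
In this section the hypotheses of Theorem \ref{t:D} are in force, so that $\tau$ is the only tracial state on $A$. We fix $p\geq1$ and a Dixmier trace $\Tr_\omega$. For $T$ in the weak Schatten ideal $\sL^{p,\infty}$ we put
\[
V(T):=\Tr_\omega(|T|^p).
\]
The summability hypothesis is that $R:=(i+D)^{-1}\in\sL^{p,\infty}$ and $V(R)>0$. The function $V$ is additive on direct sums, and it does not increase when $T$ is multiplied by a contraction. It only depends on $T$ modulo the closure $\sL_0^{p,\infty}$ of the finite rank operators, see \cite[Chapter IV.2]{Co94}.

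Following \cite[Section 4]{Kaa}, a \emph{finitely generated differentiable module} is a Hilbert $A$-module $X$ with topological generators $\xi_1,\dots,\xi_k$ whose Gram matrix $G:=(\langle\xi_i,\xi_j\rangle)$ lies in $M_k(\sA)$. We have $X\cong\ov{GA^k}$. This module is projective unless $0$ is an accumulation point of the spectrum of $G$.

The generators define an operator $\Phi:X\wh\otimes_AH\to H^k$ with $\Phi\Phi^*=G$. Kaad's unbounded Kasparov product consists of the modular operator $\De:=\Phi^*\Phi$ and the closure $D_\De$ of $\Phi^*D\Phi$, which is selfadjoint by \cite[Section 5]{Kaa}. The operator $D_\De$ behaves like a Dirac operator on a non-compact space that has been rescaled by $\De$. We therefore localize and undo the rescaling. Put $R_\De:=(i+D_\De)^{-1}$.

\begin{dfn}
The \emph{volume} of the unbounded Kasparov product is
\[
\Vol(X):=\sup\big\{V\big(R_\De\,\De f(\De)\big)\ \big|\ f\in C_c^\infty(0,\infty),\ 0\leq f\leq1\big\}.
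\]
\end{dfn}

\begin{prop}\label{p:weyl}
The operators $R_\De\De f(\De)$ belong to $\sL^{p,\infty}$, and
\[
\Vol(X)=V(R)\,d_\tau(G).
\]
\end{prop}
\begin{proof}
The polar decomposition of $\Phi$ identifies $X\wh\otimes_AH$ with $\ov{GH^k}$, $\Phi$ with $G^{1/2}$ and $\De$ with $G$. Let $f\in C_c^\infty(0,\infty)$ and put $u:=f(G)$. Then $G^{1/2}u$ is a smooth function of $G$, so it preserves $\Dom(D)$ and has a bounded commutator with $D$. On $\Dom(D)$ we thus have
\[
(i+D_\De)u=Gu(i+D)+G^{1/2}B,\qquad B:=[D,G^{1/2}u]+iG^{-1/2}u-iG^{1/2}u .
\]
It follows that
\[
uR=R_\De Gu+R_\De G^{1/2}BR .
\]
Hence $R_\De Gu\in\sL^{p,\infty}$. As $f$ was arbitrary, $R_\De G^{1/2}$ is compact, so the last term lies in $\sL_0^{p,\infty}$. This shows that
\[
\Vol(X)=\nu(G):=\sup_{0\leq f\leq1}V(f(G)R).
\]

The right hand side makes sense for every positive matrix $G$ over $A$. It is additive on direct sums, since $V(f(G)R)$ increases with $f$, and $\nu(1)=V(R)$. We claim that $G\precsim G'$ implies $\nu(G)\leq\nu(G')$. For every matrix $z$ over $A$ we have $[z,R]\in\sL_0^{p,\infty}$. This holds for matrices over $\sA$ because $[z,R]=R[D,z]R$, and in general by continuity. Given $f$, fact (C1) provides a contraction $z$ and a function $f_1\in C_c^\infty(0,\infty)$ with $0\leq f_1\leq 1$, $z^*z=f(G)^2$ and $f_1(G')z=z$. Then
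\[
V(f(G)R)=V(zR)=V(f_1(G')Rz)\leq V(f_1(G')R),
\]
which proves the claim.

Let $j,l\in\mathbb N$. By Theorem \ref{t:B}, we have $G^{\oplus l}\precsim1_j$ when $d_\tau(G)<j/l$, and $1_j\precsim G^{\oplus l}$ when $d_\tau(G)>j/l$. Therefore $\nu(G)=V(R)\,d_\tau(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
Let $G$ and $G'$ be the Gram matrices of $X$ and $Y$. By Proposition \ref{p:triple} and Theorem \ref{t:B}, the algebra $A$ has strict comparison and stable rank one. For algebras of stable rank one, Coward, Elliott and Ivanescu showed that $G\precsim G'$ if and only if $X$ is isomorphic to a closed submodule of $Y$, and that $[G]=[G']$ if and only if $X\cong Y$, \cite[Theorem 3]{CEI}. Part (1) thus follows from Proposition \ref{p:weyl}, and so does the fact that isomorphic modules have the same volume.

Suppose that neither module is projective and that $\Vol(X)=\Vol(Y)$. Since $\tau$ is faithful and $0$ is an accumulation point of the spectrum of $G$, we have
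\[
d_\tau((G-\ep)_+)<d_\tau(G)=d_\tau(G')\qquad\text{for all }\ep>0 .
\]
Hence $G\precsim G'$. By symmetry $[G]=[G']$, so $X\cong Y$.
\end{proof}

\section{Appendix: The volume estimate}
We derive Proposition \ref{p:vol} from the Nash inequality by De Giorgi's iteration. The constants $C_1,C_2,C_3$ below depend on $N$ and on the constant $C$ in \eqref{eq:nash}.

\begin{lemma}\label{l:fk}
Suppose that $a\in\sA$ is positive and that its support projection has trace at most $\mu$, where $0<\mu\leq(2C)^{-2}$. Then $\|a\|_2\leq C_1\mu^{1/N}\|\pa a\|_2$.
\end{lemma}
\begin{proof}
We have $\|a\|_1\leq\mu^{1/2}\|a\|_2$. Apply \eqref{eq:nash} with the value $\la\geq1$ for which $C\la^{N/2}\mu^{1/2}=1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:vol}]
Put $L:=1+\|\pa h\|_q$. For $j\geq0$ let $t_j:=\frac34-2^{-j-2}$, and let $\mu_j$ be the trace of the spectral projection of $h$ for $(t_j,1]$. Since $\tau(h^2)\geq\mu_0/4$, it suffices to bound $\mu_0$ from below. We may suppose that $\mu_0\leq(2C)^{-2}$.

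Fix a smooth function $\theta:\mathbb R\to[0,1]$ with $\theta(t)=0$ for $t\leq0$ and $\theta(t)=1$ for $t\geq1$. Put $u_j:=\theta(2^{j+3}(h-t_j))$. Lemma \ref{l:calc} gives $\|\pa u_j\|_q\leq2^{j+3}[\theta]L$. The support projection of $u_j$ has trace at most $\mu_j$, so the Leibniz rule and H\"older's inequality give
\[
\|\pa(u_j^2)\|_2\leq C_2\,2^jL\,\mu_j^{1/2-1/q}.
\]
We also have $\|u_j^2\|_2^2\geq\mu_{j+1}$. Applying Lemma \ref{l:fk} to $u_j^2$, and recalling that $q=2N$, we obtain
\[
\mu_{j+1}\leq C_3\,4^jL^2\mu_j^{1+1/N}.
\]

If $C_3L^2\mu_0^{1/N}\leq4^{-N}$, then $\mu_j\leq4^{-Nj}\mu_0$ for all $j$ by induction. The spectral projection of $h$ for $(3/4,1]$ then has trace zero. This is impossible, since $\|h\|=1$ and $\tau$ is faithful. Hence $\mu_0\geq(4^NC_3)^{-N}L^{-q}$.
\end{proof}

\begin{thebibliography}{AGKP}

\bibitem[AGKP]{AGKP} T.~Amrutam, D.~Gao, S.~Kunnawalkam Elayavalli and G.~Patchell, \emph{Strict comparison in reduced group $C^*$-algebras}, Invent. Math. \textbf{242} (2025).

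\bibitem[APTV]{APTV} R.~Antoine, F.~Perera, H.~Thiel and E.~Vilalta, \emph{Pure $C^*$-algebras}, arXiv:2406.11052.

\bibitem[BJ]{BJ} S.~Baaj and P.~Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $C^*$-modules hilbertiens}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{296} (1983).

\bibitem[CR]{CR} I.~Chatterji and K.~Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[Co89]{Co89} A.~Connes, \emph{Compact metric spaces, Fredholm modules, and hyperfiniteness}, Ergodic Theory Dynam. Systems \textbf{9} (1989).

\bibitem[Co94]{Co94} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem[Co96]{Co96} A.~Connes, \emph{Gravity coupled with matter and the foundation of non-commutative geometry}, Comm. Math. Phys. \textbf{182} (1996).

\bibitem[Co13]{Co13} A.~Connes, \emph{On the spectral characterization of manifolds}, J. Noncommut. Geom. \textbf{7} (2013).

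\bibitem[CEI]{CEI} K.~Coward, G.~Elliott and C.~Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. \textbf{623} (2008).

\bibitem[CP]{CP} J.~Cuntz and G.~Pedersen, \emph{Equivalence and traces on $C^*$-algebras}, J. Funct. Anal. \textbf{33} (1979).

\bibitem[DHR]{DHR} K.~Dykema, U.~Haagerup and M.~R{\o}rdam, \emph{The stable rank of some free product $C^*$-algebras}, Duke Math. J. \textbf{90} (1997).

\bibitem[HT]{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, \emph{Random matrices and $K$-theory for exact $C^*$-algebras}, Doc. Math. \textbf{4} (1999).

\bibitem[Kaa]{Kaa} J.~Kaad, \emph{The unbounded Kasparov product by a differentiable module}, J. Noncommut. Geom. \textbf{15} (2021), arXiv:1509.09063.

\bibitem[KV]{KV} E.~Kirchberg and G.~Vaillant, \emph{On $C^*$-algebras having subexponential, polynomial and linear growth}, Invent. Math. \textbf{108} (1992).

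\bibitem[Lin]{Lin} H.~Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. \textbf{289} (2025), arXiv:2301.09250.

\bibitem[LP]{LP} F.~Lust-Piquard and G.~Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. \textbf{29} (1991).

\bibitem[LN]{LN} R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID factors on non-amenable groups}, European J. Combin. \textbf{32} (2011).

\bibitem[MS]{MS} H.~Matui and Y.~Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012).

\bibitem[Mes]{Mes} B.~Mesland, \emph{Unbounded bivariant $K$-theory and correspondences in noncommutative geometry}, J. Reine Angew. Math. \textbf{691} (2014).

\bibitem[Nar]{Nar} P.~Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. \textbf{406} (2022).

\bibitem[NR]{NR} G.~Niblo and L.~Reeves, \emph{Groups acting on $\mathrm{CAT}(0)$ cube complexes}, Geom. Topol. \textbf{1} (1997).

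\bibitem[Oza]{Oza} N.~Ozawa, \emph{Proximality and selflessness for group $C^*$-algebras}, arXiv:2508.07938.

\bibitem[Ri83]{Rie83} M.~Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. \textbf{46} (1983).

\bibitem[Ri88]{Rie88} M.~Rieffel, \emph{Projective modules over higher-dimensional noncommutative tori}, Canad. J. Math. \textbf{40} (1988).

\bibitem[Ro11]{Rob11} L.~Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011).

\bibitem[Ro13]{Rob13} L.~Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. \textbf{113} (2013).

\bibitem[R{\o}r]{Ror} M.~R{\o}rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992).

\bibitem[RW]{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

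\bibitem[Szp]{Szp} E.~Szpilrajn, \emph{La dimension et la mesure}, Fund. Math. \textbf{28} (1937).

\bibitem[Tom]{Tom} A.~Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. \textbf{167} (2008).

\bibitem[Vil]{Vil} J.~Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[Win]{Win} W.~Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012).

\end{thebibliography}

\end{document}
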